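\documentclass[a4paper, 11pt]{article}
\title{Homotopy types and quotients of real algebraic sets equipped with a finite group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{cor}[de]{Corollary}
\newtheorem{lem}[de]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[de]{Remark}
\newtheorem{ex}[de]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AS}{\mathcal{AS}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\et}{\mathrm{et}}

\begin{document}

\maketitle

\begin{abstract}
We prove a global restriction on the equivariant homotopy type of a compact real algebraic set, with arbitrary singularities, on which a finite group acts. Arc-symmetric sets need not satisfy it: for a group $G$ of order $256$, we construct a compact nonsingular $G$-$\AS$-set which is not equivariantly homotopy equivalent to any compact real algebraic $G$-set. The same obstruction decides exactly which free actions on closed surfaces have a real algebraic model with an algebraic quotient.
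\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{GF} and \cite{Pri}, G. Fichou and F. Priziac constructed additive invariants of real algebraic sets equipped with an action of a finite group $G$ (see \cite{Pri-C} for quotients by compact groups). Both work in the larger category of $G$-$\AS$-sets, the Boolean combinations of arc-symmetric sets. One reason is that the quotient of a compact real algebraic set by a free action is arc-symmetric, but in general not algebraic. This raises two questions. Does the larger category contain new equivariant topological types? Can the quotient be made algebraic by choosing a better model?

What is known without a group action suggests that singular algebraic models are very flexible. The local conditions on Euler characteristics of links satisfied by real algebraic sets hold for arc-symmetric sets as well (\cite{MCP-ACF}, \cite{KP}). Every closed PL manifold is homeomorphic to a real algebraic set (\cite{AK-PL}). Some closed manifolds have no nonsingular model whose homology is algebraic (\cite{BD}), but this obstruction disappears when singularities are allowed (\cite{AK-H}). With a group action, K. H. Dovermann and M. Masuda conjectured that every closed smooth $G$-manifold even has a nonsingular algebraic model, and this was proved for several classes of groups (see \cite{DM}, \cite{Dov}).

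We show that there is an obstruction which survives arbitrary singularities and depends only on the equivariant homotopy type. Its main consequence is the following (corollary \ref{maincor}).

\begin{quote}
\emph{There exist a group $G$ of order $256$ and a compact connected nonsingular $G$-$\AS$-set of dimension $7$ which is not equivariantly homotopy equivalent to any compact real algebraic $G$-set, singular or not.}
\end{quote}

In particular, this set is not equivariantly homeomorphic to any real algebraic $G$-set. So the conjecture above cannot hold even if one allows singular models and replaces diffeomorphisms by homotopy equivalences of compact sets. The statement remains true for chains of equivariant maps inducing isomorphisms in homology modulo $2$, and there is a singular example of dimension $3$.

The obstruction comes from the second question. Call a class of $H_2(G,\Z_2)$ \emph{flat} if it is a sum of classes represented by tori and Klein bottles. We prove that a free action on a closed surface $N$ has a real algebraic model with an algebraic quotient if and only if the class of $N/G$ is flat (theorem \ref{thquotient}). We then show that, in a compact real algebraic $G$-set, the way in which the fixed point sets are attached to one another can force such a quotient to be generically algebraic (theorem \ref{thlaw}). For a family of projective bundles over surfaces, flatness turns out to be equivalent both to having a nonsingular model and to having an algebraic homotopy type (theorem \ref{thmain}). We do not obtain a criterion for arbitrary $G$-$\AS$-sets, and our method says nothing when $G$ is trivial.

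Additive invariants, on the other hand, cannot tell the two categories apart: for every finite group, they are determined by their values on compact nonsingular real algebraic $G$-sets (theorem \ref{thadditive}).

Several ingredients come from earlier work. The quotient of $H_2(G,\Z_2)$ by the flat classes is the unoriented Bogomolov multiplier of O. Cruz, G. Ortega and C. Segovia (\cite{COS}). Lemma \ref{lemresidue} is a real version of F. Bogomolov's criterion for a Brauer class to be unramified (\cite{Bog}), and the groups of proposition \ref{propgroup} are modelled on his examples. E. Samperton used the Bogomolov multiplier to obstruct the extension of actions from surfaces to $3$-manifolds (\cite{Sam}). Quotients were related to algebraic realization problems by D. Y. Suh (\cite{Suh}), and the simplification of actions by blowings-up used in the last section is due to A. Wasserman (\cite{Was}).
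\\

The text is organized in the following way.

Section \ref{secprelim} fixes the conventions and introduces flat classes. Section \ref{secsurf} deals with free actions on surfaces. In section \ref{seclaw}, we establish the restriction on singular real algebraic $G$-sets, using normalizations and semialgebraic chains. In section \ref{sechomotopy}, we read this restriction on the homotopy type and prove the main result. Section \ref{secadd} is about additive invariants.

All the groups which act are finite. Unless other coefficients are indicated, homology and cohomology have coefficients in $\Z_2 := \Z/2\Z$.

\section{Real algebraic $G$-sets, torsors and flat classes} \label{secprelim}

\subsection{Real algebraic $G$-sets and semialgebraic chains} \label{subsecconv}

A \emph{real algebraic $G$-set} is a real algebraic set $X$ with an action of $G$ by biregular isomorphisms. After an equivariant biregular embedding, the action is the restriction of a linear one, and we always assume this. The geometric quotient is then the image of $X$ under generators of the algebra $\mathcal{P}(X)^G$ of invariant polynomial functions. It is a semialgebraic set homeomorphic to the orbit space, and we denote it by $X/G$. For these facts, and for the definition of $G$-$\AS$-sets, see \cite{Pri}, sections 2 and 3.

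A \emph{variety} is a reduced quasi-projective scheme over $\R$, and is denoted by a bold letter. To a real algebraic set $X$ we associate the variety $\mathbf{X} := \mathrm{Spec}\, \mathcal{P}(X)$. The Zariski closure of $X/G$ is $(\mathbf{X}/G)(\R)$, so $X/G$ is algebraic if and only if every real point of $\mathbf{X}/G$ comes from $X$. Recall that, in a smooth irreducible variety, the real points of a dense open subset are dense in the real locus for the Euclidean topology.

We use the semialgebraic chains of \cite{MCP}, Appendix, on compact semialgebraic sets. If $\dim Z \leq k$, a $k$-chain of $Z$ is a semialgebraic function $Z \rightarrow \Z_2$, up to modification on a subset of dimension less than $k$. In particular $k$-chains of $Z$ can be multiplied, and $H_k(Z)$ is the group of $k$-cycles. We write $[A]$ for the $k$-chain given by a semialgebraic subset $A \subset Z$. The push-forward by a continuous semialgebraic map is the sum over the generic fibres, and it commutes with the boundary.

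The fundamental chain of a nonempty compact real algebraic set is a nonzero cycle (\cite{BCR}, chapter 11). Hence the dimension of such a set is the highest degree in which its homology is nonzero.

Two realization theorems will be needed.

\begin{theo}[\cite{AK}, Theorem 2.8.4] \label{thtognoli}
Let $f$ be a smooth map from a closed manifold $S$ to a nonsingular real algebraic set $B$. Suppose that $f$ is bordant to a regular map from a compact nonsingular real algebraic set to $B$. Then $S$ is diffeomorphic to a nonsingular real algebraic set on which $f$ is homotopic to a regular map.
\end{theo}

\begin{theo}[\cite{DMP}, see also \cite{DM}] \label{thdmp}
The boundary of a compact smooth $G$-manifold is equivariantly diffeomorphic to a nonsingular real algebraic $G$-set.
\end{theo}

Applied to $M \sqcup M$, the second theorem shows that any closed smooth $G$-manifold $M$ is equivariantly diffeomorphic to a union of connected components of a compact nonsingular real algebraic $G$-set. In this way we regard $M$ as a compact nonsingular $G$-$\AS$-set.

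\subsection{Totally real torsors}

Let $\mathbf{P} \rightarrow \mathbf{U}$ be a $G$-torsor and $u \in \mathbf{U}(\R)$. If $x \in \mathbf{P}(\C)$ lies over $u$, then $\overline{x} = \sigma x$ for a unique $\sigma \in G$, and $\sigma^2 = 1$. The conjugacy class $\sigma(u)$ of $\sigma$ only depends on $u$, and is locally constant on $\mathbf{U}(\R)$.

\begin{de}
The torsor is \emph{totally real} if $\sigma(u) = 1$ for all $u \in \mathbf{U}(\R)$.
\end{de}

In this case $\mathbf{P}(\R) \rightarrow \mathbf{U}(\R)$ is a principal $G$-bundle. If $\mathbf{U}$ is smooth and irreducible, a torsor which is totally real over a dense open subset is totally real.

\subsection{Flat classes}

For $\epsilon = \pm 1$, set $\Lambda_{\epsilon} := \langle a, b ~|~ bab^{-1} = a^{\epsilon} \rangle$. This is the fundamental group of an aspherical surface $\Sigma_{\epsilon}$, the torus if $\epsilon = 1$ and the Klein bottle if $\epsilon = -1$.

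\begin{de}
Let $\Fl(G) \subset H_2(G)$ be the subspace spanned by the classes $\varphi_*[\Sigma_{\epsilon}]$, for all homomorphisms $\varphi : \Lambda_{\epsilon} \rightarrow G$, $\epsilon = \pm 1$. We call its elements \emph{flat}.

Let $N$ be a closed surface, or a compact real algebraic set of dimension at most $2$, with a free action of $G$. We denote by $\cl(N) \in H_2(G)$ the image of the $2$-cycle $[N/G]$ under the classifying map $N/G \rightarrow BG$.
\end{de}

The class of a projective plane is flat. Indeed, the homomorphism $\Lambda_{-1} \rightarrow \Z_2$ which is nontrivial on $a$ and trivial on $b$ does not lift to $\Z/4\Z$, so it represents the generator of $H_2(\Z_2)$.

\begin{lem} \label{lemcentral}
Let $H$ be a central elementary abelian $2$-subgroup of $G$ and let $p : G \rightarrow G/H$ be the projection. If $c \in H_2(G)$ and $p_* c \in p_* \Fl(G)$, then $c$ is flat.
\end{lem}

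\begin{proof}
By duality, it suffices to show that a class $\alpha \in H^2(G)$ which vanishes on $\Fl(G)$ comes from $G/H$. Let $\widetilde{G}$ be the central extension of $G$ by $\Z_2$ defined by $\alpha$, and let $\widetilde{H}$ be the preimage of $H$. By hypothesis, every homomorphism $\Lambda_{\epsilon} \rightarrow G$ lifts to $\widetilde{G}$.

Let $h \in H$ and $g \in G$. Taking $\epsilon = 1$ and $(a,b) \mapsto (h,g)$, we see that $\widetilde{H}$ is central. Taking $\epsilon = -1$ and $(a,b) \mapsto (h,1)$, we see that it has exponent $2$. Thus $\widetilde{H} = \Z_2 \times H'$ for a central subgroup $H'$, and $\alpha$ is the pull-back of the class of the extension $\widetilde{G}/H' \rightarrow G/H$.
\end{proof}

We now produce classes which are not flat.

\begin{prop} \label{propgroup}
Let $S$ be a closed connected surface with $d := \dim H_1(S) \geq 3$, and set $r := \frac{d(d+1)}{2} - 1$. There exist a group $G$ of order $2^{d+r}$ and a connected principal $G$-bundle $N \rightarrow S$ such that
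\begin{enumerate}
	\item the elements $g \in G$ with $g^2 = 1$ form a central subgroup $H \cong \Z_2^r$,
	\item $\cl(N)$ is not flat.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V := H_1(S)$ and let $\psi : \pi_1(S) \rightarrow V$ be the natural map. It defines a linear form $\lambda := \langle \psi^* \cdot \, , [S] \rangle$ on $H^2(V)$. By Poincar\'e duality, the bilinear form $(x,y) \mapsto \lambda(xy)$ on $H^1(V)$ has rank $d$. So $\ker \lambda$ has dimension $r$. A basis of $\ker \lambda$ defines a central extension
$$1 \rightarrow H = \Z_2^r \rightarrow G \stackrel{p}{\longrightarrow} V \rightarrow 1,$$
and $\psi$ lifts to $G$. The lift is surjective. Otherwise its image would meet $H$ inside a hyperplane $H'$, and the extension $G/H' \rightarrow V$ would split, although its class is a nonzero element of $\ker \lambda$. Let $N \rightarrow S$ be the connected covering given by the lift. We have $p_* \cl(N) \neq 0$ since $\lambda \neq 0$.

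Let $\Sigma$ be a closed connected surface with $\dim H^1(\Sigma) \leq 2$, and consider a map $\Sigma \rightarrow BG$. Evaluation on $[\Sigma]$ is a linear form $\mu$ on $H^2(V)$ which vanishes on $\ker \lambda$, so $\mu = 0$ or $\mu = \lambda$. The form $(x,y) \mapsto \mu(xy)$ has rank at most $2$, hence $\mu = 0$.

For $\Sigma = \Sigma_{\pm 1}$, this gives $p_* \Fl(G) = 0$ and proves (2). For $\Sigma = \PP^2(\R)$, it shows that no element of order $2$ of $G$ has a nontrivial image in $V$, which proves (1).
\end{proof}

\begin{ex} \label{ex256}
If $S$ is the connected sum of three projective planes, then $d = 3$, $r = 5$ and $G$ has order $256$. It is generated by $a_1, a_2, a_3$, subject to the relation $a_1^2 a_2^2 a_3^2 = 1$ and to the condition that squares and commutators are central of order at most $2$.
\end{ex}

\section{Quotient of a real algebraic surface by a free action} \label{secsurf}

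\subsection{The class of a totally real quotient}

For a field $K$, we denote by $\Gal_K$ its absolute Galois group. If $K$ is the function field of a smooth irreducible variety, a prime divisor with function field $k$ gives a residue map $H^2(\Gal_K) \rightarrow H^1(\Gal_k)$. We refer to \cite{CTS}, sections 1.4 and 2.3, for its description by the Hochschild--Serre spectral sequence and its relation with the Gysin sequence.

\begin{lem} \label{lemresidue}
Let $K$ be as above, let $\rho : \Gal_K \rightarrow G$ be a continuous homomorphism and let $\alpha \in H^2(G)$ vanish on $\Fl(G)$. Then all the residues of $\rho^* \alpha$ are zero.
\end{lem}

\begin{proof}
The completion of $K$ along a prime divisor is $k((t))$, with Galois group $\widehat{\Z}(1) \rtimes \Gal_k$. The residue is the restriction to this group, followed by the edge map
$$H^2\left(\widehat{\Z}(1) \rtimes \Gal_k\right) \rightarrow H^1\left(\Gal_k, H^1(\widehat{\Z}(1))\right) = \mathrm{Hom}(\Gal_k, \Z_2).$$
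Let $\tau \in \Gal_k$. As $k$ contains $\R$, $\tau$ acts on the roots of unity either trivially or by complex conjugation. It therefore acts on $\widehat{\Z}(1)$ by a sign $\epsilon$. Sending $a$ to a topological generator of $\widehat{\Z}(1)$ and $b$ to $\tau$, we obtain a morphism of extensions
$$\varphi : \Lambda_{\epsilon} = \Z \rtimes \Z \rightarrow \widehat{\Z}(1) \rtimes \Gal_k.$$
The edge map of $\Z \rtimes \Z$ is the isomorphism $H^2(\Lambda_{\epsilon}) \cong \Z_2$. By naturality, the value of the residue at $\tau$ is $\langle \alpha, (\rho \varphi)_* [\Sigma_{\epsilon}] \rangle = 0$.
\end{proof}

Set $C := \Gal(\C/\R)$. The next lemma is a standard case of localization in equivariant cohomology.

\begin{lem} \label{lemvanish}
Let $\mathbf{Y}$ be a smooth projective surface with real locus $Y$. Let $\xi \in H^2_C(\mathbf{Y}(\C))$, and suppose that the restriction of $\xi$ to $H^2_C(Y) = H^2(Y \times BC)$ is the pull-back of a class $\xi_0 \in H^2(Y)$. Then $\langle \xi_0, [Y] \rangle = 0$.
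\end{lem}

\begin{proof}
Remove from $\mathbf{Y}(\C)$ an invariant open tubular neighbourhood of $Y$, and divide by $C$. We get a compact $4$-manifold $Q$, whose boundary is the projectivized normal bundle of $Y$. The class $\xi$ induces a class on $Q$, whose restriction to $\partial Q$ is the pull-back of $\xi_0$. The class $w \in H^1(Q)$ of the double covering is nonzero on each fibre $\PP^1(\R)$ of $\partial Q \rightarrow Y$. Hence $\langle \xi_0, [Y] \rangle = \langle \xi w, [\partial Q] \rangle = 0$.
\end{proof}

Now let $\Gamma$ be a finite group acting freely on a compact real algebraic set $T$. Suppose that the irreducible components of $T$ have dimension $2$ and are permuted transitively. Then $\mathbf{T}/\Gamma$ is an irreducible surface, with function field $K$. The generic fibre of $\mathbf{T} \rightarrow \mathbf{T}/\Gamma$ is a $\Gamma$-torsor, given by a homomorphism $\rho : \Gal_K \rightarrow \Gamma$.

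\begin{prop} \label{propkey}
Let $p : G \rightarrow \Gamma$ be a homomorphism. Suppose that
\begin{enumerate}
	\item $\mathbf{T} \rightarrow \mathbf{T}/\Gamma$ is a totally real torsor over some dense open subset,
	\item $\rho$ lifts to a continuous homomorphism $\Gal_K \rightarrow G$.
\end{enumerate}
Then $\cl(T) \in p_* \Fl(G)$.
\end{prop}

\begin{proof}
Let $\mathbf{B} \subset \mathbf{T}/\Gamma$ be the open subset over which the action is free. It contains $T/\Gamma$. Let $\mathbf{U} \rightarrow \mathbf{B}$ be a resolution of singularities and let $\mathbf{P} \rightarrow \mathbf{U}$ be the induced $\Gamma$-torsor. It is totally real by (1), because $\mathbf{U}$ is smooth and irreducible. The map $\mathbf{P}(\R) \rightarrow T$ is proper, and bijective outside subsets of dimension at most $1$. So $\mathbf{P}(\R)$ is a closed surface and $\cl(\mathbf{P}(\R)) = \cl(T)$.

Choose a smooth projective compactification $\mathbf{Y}$ of $\mathbf{U}$. The set $\mathbf{U}(\R) = \mathbf{P}(\R)/\Gamma$ is compact and dense in $Y := \mathbf{Y}(\R)$, hence equal to $Y$.

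Let $\alpha \in H^2(\Gamma)$ vanish on $p_* \Fl(G)$. We have to prove that $\langle \alpha, \cl(T) \rangle = 0$. Evaluating $\alpha$ on the torsor $\mathbf{P}$ gives a class $\alpha_{\mathbf{P}} \in H^2_{\et}(\mathbf{U})$. By (2) and lemma \ref{lemresidue}, applied to $p^* \alpha$, it has no residue along the prime divisors of $\mathbf{Y}$.

It follows that $\alpha_{\mathbf{P}}$ extends to $\mathbf{Y}$. Indeed, remove finitely many closed points of $\mathbf{Y} \setminus \mathbf{U}$, so as to obtain an open subset $\mathbf{Y}'$ in which the complement of $\mathbf{U}$ is a smooth curve $\mathbf{D}$. By purity, $H^2_{\et}(\mathbf{Y}) = H^2_{\et}(\mathbf{Y}')$ and the sequence
$$H^2_{\et}(\mathbf{Y}') \rightarrow H^2_{\et}(\mathbf{U}) \rightarrow H^1_{\et}(\mathbf{D})$$
is exact. A class of $H^1_{\et}(\mathbf{D})$ which vanishes at the generic points is zero.

The \'etale cohomology of a variety is the $C$-equivariant cohomology of its complex points, compatibly with the classes of torsors (\cite{Cox}). So we obtain a class $\xi \in H^2_C(\mathbf{Y}(\C))$. As $\mathbf{P}$ is totally real, the covering which it induces over $Y \times BC$ is $\mathbf{P}(\R) \times BC$. The restriction of $\xi$ is therefore the pull-back of the class $\xi_0 \in H^2(Y)$ obtained by evaluating $\alpha$ on $\mathbf{P}(\R) \rightarrow Y$. Lemma \ref{lemvanish} gives $\langle \alpha, \cl(T) \rangle = \langle \xi_0, [Y] \rangle = 0$.
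\end{proof}

\subsection{Models with an algebraic quotient}

\begin{theo} \label{thquotient}
Let $N$ be a closed smooth surface with a free action of a finite group $G$, such that $N/G$ is connected. The following conditions are equivalent:
\begin{enumerate}
	\item $\cl(N)$ is flat,
	\item $N$ is equivariantly diffeomorphic to $\mathbf{P}(\R)$, for a totally real $G$-torsor $\mathbf{P} \rightarrow \mathbf{U}$ over a smooth affine surface whose real points are Zariski dense,
	\item $N$ is equivariantly diffeomorphic to a nonsingular real algebraic $G$-set whose geometric quotient is algebraic,
	\item $N$ is equivariantly homotopy equivalent to a compact real algebraic $G$-set whose geometric quotient is algebraic.
\end{enumerate}
\end{theo}

\begin{proof}
Under condition (2), embed $\mathbf{P}$ as a closed subvariety of a representation of $G$ and set $X := \mathbf{P}(\R)$. This set is Zariski dense in $\mathbf{P}$, so $\mathbf{X}/G = \mathbf{U}$, and (3) holds. Clearly (3) implies (4).

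Let $X$ be as in (4). The action on $X$ is free, $\dim X = 2$ and $H_2(X/G) = \Z_2$. Let $T$ be the union of the translates of a $2$-dimensional irreducible component of $X$. The nonzero cycle $[T/G]$ generates $H_2(X/G)$, so $\cl(T) = \cl(N)$. Over a real point of $\mathbf{T}/G \subset \mathbf{X}/G$ lies an orbit of real points. Proposition \ref{propkey}, with $p$ the identity, gives (1).
\\

It remains to deduce (2) from (1). Embed $G$ in $O_n(\R)$, with $n := |G|$, and let $\mathbf{E}$ be the affine variety of $(n+4) \times n$ matrices $A$ such that $\det({}^t\!A A) \neq 0$. The group $G$ acts freely on it by $g \cdot A := A g^{-1}$. The space $\mathbf{E}(\R)$ retracts onto the Stiefel manifold $V_n(\R^{n+4})$, so it is $3$-connected. Hence $B_0 := \mathbf{E}(\R)/G$ is a connected component of the nonsingular real algebraic set $B := (\mathbf{E}/G)(\R)$, it classifies principal $G$-bundles over surfaces, and $H_2(B_0) = H_2(G)$.

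We first represent each class $\varphi_*[\Sigma_{\epsilon}]$ by a regular map. Let $m := 2n$ and $\zeta := e^{2 i \pi/m}$. The homomorphism $\varphi$ factors through the finite group $\Lambda := \Lambda_{\epsilon}/\langle a^m, b^m \rangle$. This group acts linearly on $X := \mathbb{S}^1 \times \mathbb{S}^1 \subset \R^4$ by
$$a \cdot (z,w) := (\zeta z, w), \qquad b \cdot (z,w) := (z^{\epsilon}, \zeta w),$$
with orbit space $\Sigma_{\epsilon}$. The same formulas give a free action on $\mathbf{X}(\C) = (\C^*)^2$, where the real structure is $(z,w) \mapsto (1/\overline{z}, 1/\overline{w})$. Suppose that this conjugate point is equal to $a^j b^l \cdot (z,w)$. Comparing moduli gives $|w| = 1$, so $\zeta^l = 1$ and $b^l = 1$, and then $|z| = 1$. So $\mathbf{X} \rightarrow \mathbf{X}/\Lambda$ is totally real, and $X/\Lambda$ is a nonsingular real algebraic set.

By the connectivity of $\mathbf{E}(\R)$, there is a continuous $\varphi$-equivariant map $X \rightarrow \mathbf{E}(\R)$. As $\mathbf{E}(\R)$ is open in the space of matrices, Weierstrass approximation and averaging allow us to take it polynomial. It induces a regular map $X/\Lambda \rightarrow B$, with values in $B_0$, which represents $\varphi_*[\Sigma_{\epsilon}]$.

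Let $f : N/G \rightarrow B_0$ classify $N$. The unoriented bordism class of a map from a closed surface to a connected space is determined by the image of the fundamental class and the parity of the Euler characteristic (\cite{CF}). By (1), $f$ is therefore bordant to a disjoint union of maps $X/\Lambda \rightarrow B_0$ as above and, possibly, of a constant map on $\PP^2(\R)$.

Theorem \ref{thtognoli} provides a nonsingular model $Y$ of $N/G$ on which $f$ is homotopic to a regular map. This map extends to a morphism $\mathbf{U} \rightarrow \mathbf{E}/G$ on a smooth affine open subset $\mathbf{U} \subset \mathbf{Y}$ containing $Y$. The pull-back $\mathbf{P}$ of $\mathbf{E}$ is totally real because $Y$ is sent into $B_0$, and $\mathbf{P}(\R)$ is equivariantly diffeomorphic to $N$.
\end{proof}

Together with proposition \ref{propgroup}, this gives:

\begin{cor}
Let $S$ be a closed connected surface. All the finite Galois coverings of $S$ have a real algebraic model with an algebraic quotient if and only if $\chi(S) \geq 0$.
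\end{cor}

\section{A restriction on the fixed point sets of compact real algebraic $G$-sets} \label{seclaw}

In this section and the next one, we assume that \emph{all the elements of order $2$ of $G$ are central}. Together with the identity, they form a subgroup $H \cong \Z_2^r$. Set $\Gamma := G/H$ and let $p : G \rightarrow \Gamma$ be the projection.

Fix a basis $\chi_1, \ldots, \chi_r$ of the group of characters $H \rightarrow \{\pm 1\}$, and set $H_i := \ker \chi_i$. Each $G/H_i$ is a central extension of $\Gamma$ by $H/H_i \cong \Z_2$, whose class we denote by $\beta_i \in H^2(\Gamma)$. The class of the extension $G$ is $(\beta_1, \ldots, \beta_r)$.

Below, the fixed point set $X^H$ is regarded as a subset of each quotient $X^{H_i}/H$. No assumption is made on singularities.

\begin{theo} \label{thlaw}
Suppose $r \geq 1$. Let $X$ be a compact real algebraic $G$-set such that $\Gamma$ acts freely on $X^H$, $\dim X^H \leq 2$, and $\dim X^{H_i} \leq 3$ for all $i$. Then:
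\begin{enumerate}
	\item the boundary $z_i$ of the $3$-chain $[X^{H_i}/H]$ is supported in $X^H$,
	\item the product of the $2$-chains $z_1, \ldots, z_r$ is equal to $[T]$, for a $\Gamma$-invariant algebraic subset $T$ of $X^H$,
	\item the class $\cl(T) \in H_2(\Gamma)$ belongs to $p_* \Fl(G)$.
\end{enumerate}
\end{theo}

\begin{proof}
We begin with an algebraic description of $z_i$. Fix $i$ and let $h$ be the nontrivial element of $H/H_i$. Let $\mathbf{W}$ be the normalization of the union of the $3$-dimensional irreducible components of $\mathrm{Spec}\, \mathcal{P}(X^{H_i})$. The group $G/H_i$ acts on $\mathbf{W}$, and the natural morphism $\nu : \mathbf{W} \rightarrow \mathbf{X}$ is finite and equivariant. In particular $\mathbf{W}(\R)$ is compact. Since $\dim X^H \leq 2$, the involution $h$ is not the identity on any component of $\mathbf{W}$.

Let $\mathbf{D}_i$ be the union of the prime divisors of $\mathbf{W}$ on which $h$ is the identity. It is invariant because $h$ is central. Outside a closed subvariety of dimension at most $1$, the normal variety $\mathbf{W}$ is smooth and the fixed locus of $h$ is the smooth divisor $\mathbf{D}_i$, along which $h$ acts as a reflection. So, outside a semialgebraic subset of dimension at most $1$, the quotient $\mathbf{W}(\R)/h$ is a $3$-manifold with boundary $\mathbf{D}_i(\R)$. This means that
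$$\partial [\mathbf{W}(\R)/h] = [\mathbf{D}_i(\R)].$$
The map $\mathbf{W}(\R)/h \rightarrow X^{H_i}/H$ is bijective outside subsets of dimension at most $2$. Pushing forward, we get $z_i = \nu_* [\mathbf{D}_i(\R)]$, which proves (1).

Let $T'$ be a $2$-dimensional irreducible component of $X^H$. Denote by $d_i(T')$ the sum of the degrees over $\mathbf{T}'$ of the components of $\mathbf{D}_i$ which map onto $\mathbf{T}'$. The images of the other components meet $\mathbf{T}'$ in dimension at most $1$. Hence the fibre of $\mathbf{D}_i$ over a generic point of $T'$ consists of $d_i(T')$ complex points. The nonreal ones come in pairs, so
$$z_i = \sum_{T'} d_i(T') \, [T'].$$
Let $T$ be the union of those $T'$ for which $d_1(T'), \ldots, d_r(T')$ are all odd. It is $\Gamma$-invariant, and (2) follows.
\\

To prove (3), we may treat each orbit of components separately, and so assume that $\Gamma$ permutes the components of $T$ transitively. Let $K$ and $\rho : \Gal_K \rightarrow \Gamma$ be as in proposition \ref{propkey}. The product $L$ of the function fields of the components of $\mathbf{T}$ is a $\Gamma$-Galois algebra over $K$. We claim that $\rho^* \beta_i = 0$ for all $i$.

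Let $L'$ be the product of the function fields of the components of $\mathbf{D}_i$ which map onto a component of $\mathbf{T}$. It is an $L$-algebra, free of odd rank, with a compatible action of $\Gamma$. By Galois descent, $L' = L \otimes_K K'$, where $K'$ is a product of fields and has odd dimension over $K$. One of these fields, say $K_i$, has odd degree over $K$. Set $L_i := L \otimes_K K_i$. This is the product of the function fields of an invariant set of components of $\mathbf{D}_i$.

The local rings of $\mathbf{W}$ along these components are discrete valuation rings. The product of their cotangent spaces $\mathfrak{m}/\mathfrak{m}^2$ is a free $L_i$-module of rank one, with a semilinear action of $G/H_i$. The involution $h$ acts linearly on each $\mathfrak{m}/\mathfrak{m}^2$, hence by a sign. This sign is $-1$: otherwise $h$ would act trivially on the graded ring of the local ring, hence on the local ring itself, and so on a component of $\mathbf{W}$.

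Choose a generator $e$ of this module and a set-theoretic section $s : \Gamma \rightarrow G/H_i$. Write $s(\gamma) e = c_{\gamma} e$ with $c_{\gamma} \in L_i^*$, and write $s(\gamma) s(\gamma') = h^{\beta(\gamma,\gamma')} s(\gamma \gamma')$, so that the cocycle $\beta$ represents $\beta_i$. Then
$$c_{\gamma} \, \gamma(c_{\gamma'}) = (-1)^{\beta(\gamma,\gamma')} c_{\gamma \gamma'}.$$
Thus the image of $\beta_i$ in $H^2(\Gamma, L_i^*)$ is zero.

A $K_i$-algebra morphism from $L_i$ to an algebraic closure $\overline{K}$ is equivariant with respect to the restriction of (a conjugate of) $\rho$ to $\Gal_{K_i}$. So $\rho^* \beta_i$ vanishes in $H^2(\Gal_{K_i}, \overline{K}^*)$. By Hilbert's Theorem 90, it vanishes in $H^2(\Gal_{K_i})$. As $[K_i : K]$ is odd, the restriction $H^2(\Gal_K) \rightarrow H^2(\Gal_{K_i})$ is injective, and the claim is proved.

The claim says that $\rho$ lifts to $G$, which is hypothesis (2) of proposition \ref{propkey}. The lift defines a $G$-torsor over a dense open subset of $\mathbf{T}/\Gamma$, whose quotient by $H$ is the restriction of $\mathbf{T} \rightarrow \mathbf{T}/\Gamma$. At a real point $u$, the elements of the class $\sigma(u)$ of this $G$-torsor have square $1$, so they lie in $H$. The quotient torsor is therefore totally real, which is hypothesis (1). We conclude that $\cl(T) \in p_* \Fl(G)$.
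\end{proof}

\section{$G$-$\AS$-sets which do not have an algebraic homotopy type} \label{sechomotopy}

\subsection{A family of projective bundles}

Keep the notation of section \ref{seclaw}, and suppose moreover that \emph{$G$ is a $2$-group and $r \geq 2$}. Let $N$ be a closed connected smooth surface with a free action of $G$. Denote by $\chi_0$ the trivial character, and let $H$ act on $\PP^r(\R)$ by
$$h \cdot (x_0 : \cdots : x_r) := (\chi_0(h) x_0 : \cdots : \chi_r(h) x_r).$$

\begin{de}
We set $M(N) := (N \times \PP^r(\R))/H$, where $H$ acts diagonally, and we let $G$ act on $M(N)$ through the first factor. We also set $M'(N) := \bigcup_{i=1}^r M(N)^{H_i}$.
\end{de}

The action is well defined because $H$ is central. The space $M := M(N)$ is a projective bundle over the surface $F := N/H$, so it is a closed connected smooth $G$-manifold of dimension $r+2$. We regard it as a compact nonsingular $G$-$\AS$-set. Then $M'(N)$ is a compact $G$-$\AS$-set of dimension $3$.

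The characters $\chi_0, \ldots, \chi_r$ are distinct, and the only two which coincide on $H_i$ are $\chi_0$ and $\chi_i$. Consequently
\begin{equation} \label{eqfixed}
M^H = F_0 \sqcup \cdots \sqcup F_r \qquad \mbox{and} \qquad M^{H_i} = W_i \sqcup \bigsqcup_{j \neq 0, i} F_j.
\end{equation}
Here $F_j \cong F$ is the section given by the $j$-th coordinate point, on which $\Gamma$ acts freely, and $W_i$ is the circle bundle given by the line through the coordinate points $0$ and $i$. The function $x_i^2/(x_0^2 + x_i^2)$ identifies $W_i/H$ with $F \times [0,1]$. Therefore
\begin{equation} \label{eqboundary}
H_3(M^{H_i}/H, M^H) = \Z_2, \mbox{ and its generator has boundary } [F_0] + [F_i].
\end{equation}

\subsection{The main theorem}

Compact semialgebraic $G$-sets are finite $G$-$CW$-complexes (\cite{PS}).

\begin{de}
Two finite $G$-$CW$-complexes are \emph{homology equivalent} if they are joined by a chain of equivariant maps between finite $G$-$CW$-complexes, in either direction, which induce isomorphisms in (nonequivariant) homology with coefficients in $\Z_2$.
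\end{de}

\begin{theo} \label{thmain}
With $G$ and $N$ as above, the following conditions are equivalent:
\begin{enumerate}
	\item $\cl(N)$ is flat,
	\item $M(N)$ is equivariantly diffeomorphic to a nonsingular real algebraic $G$-set,
	\item $M(N)$ is homology equivalent to a compact real algebraic $G$-set,
	\item $M'(N)$ is homology equivalent to a compact real algebraic $G$-set.
\end{enumerate}
\end{theo}

\begin{proof}
Suppose (1), and let $\mathbf{P} \rightarrow \mathbf{U}$ be given by theorem \ref{thquotient}. The $H$-torsor $\mathbf{P} \rightarrow \mathbf{P}/H$ is totally real, and so is its pull-back $\mathbf{P} \times \PP^r \rightarrow (\mathbf{P} \times \PP^r)/H$. Hence $M(N)$ is the real locus of the smooth quasi-projective $G$-variety $(\mathbf{P} \times \PP^r)/H$. Such a real locus is biregularly isomorphic to a nonsingular real algebraic set (\cite{BCR}, chapter 3), so (2) holds. Since fixed point sets are algebraic, (2) implies (3) and (4).
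\\

Now let $X$ be a compact real algebraic $G$-set which is homology equivalent to $M(N)$ or to $M'(N)$. We will only use the fixed point sets (\ref{eqfixed}), which are the same in both cases.

Let $f : A \rightarrow A'$ be one of the maps of the chain. Its mapping cone is acyclic and $G$ is a $2$-group. By Smith theory, the fixed point set of any subgroup in the cone is acyclic. So $f$ induces an isomorphism on the homology of the fixed point set of every subgroup. In particular, $\Gamma$ acts freely on the $H$-fixed point set of each space of the chain.

It follows that $f$ induces isomorphisms on the Borel homology groups
$$H_*^{\Gamma}(A^H) = H_*(A^H/\Gamma) \qquad \mbox{and} \qquad H_*^{H/H_i}(A^{H_i}, A^H) = H_*(A^{H_i}/H, A^H).$$
The equalities hold because $\Gamma$ acts freely on $A^H$ and $H/H_i$ acts freely on $A^{H_i} \setminus A^H$. These isomorphisms commute with the maps to $H_*(\Gamma)$ and with the boundary maps to $H_*(A^H)$, respectively.

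We can thus transport (\ref{eqfixed}) and (\ref{eqboundary}) to $X$. The sets $X^H$ and $X^{H_i}$ are compact and algebraic, so their homology shows that $\dim X^H = 2$ and $\dim X^{H_i} = 3$. Theorem \ref{thlaw} therefore applies to $X$.

The set $X^H$ has connected components $Z_0, \ldots, Z_r$, corresponding to $F_0, \ldots, F_r$. Each $Z_j$ is $\Gamma$-invariant and carries a unique nonzero $2$-cycle $\zeta_j$. The chain $[X^{H_i}/H]$ is a nonzero relative cycle of top dimension, so it generates $H_3(X^{H_i}/H, X^H)$. By (\ref{eqboundary}),
$$z_i = \zeta_0 + \zeta_i \qquad (1 \leq i \leq r).$$
This is an equality of chains, because $X^H$ carries no $3$-chain. The $\zeta_j$ have disjoint supports and $r \geq 2$, so the product of $z_1, \ldots, z_r$ is $\zeta_0$.

By theorem \ref{thlaw}, $\zeta_0 = [T]$ for an invariant algebraic set $T$ with $\cl(T) \in p_* \Fl(G)$. The cycle $[T/\Gamma]$ is nonzero and supported in $Z_0/\Gamma$, so it generates $H_2(Z_0/\Gamma) \cong H_2(F_0/\Gamma) = \Z_2$. Its image in $H_2(\Gamma)$ is then the image of $[F_0/\Gamma]$, that is $\cl(T) = p_* \cl(N)$. By lemma \ref{lemcentral}, $\cl(N)$ is flat.
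\end{proof}

\begin{cor} \label{maincor}
Let $G$ be the group of order $256$ of example \ref{ex256}. There exist a compact connected nonsingular $G$-$\AS$-set of dimension $7$ and a compact $G$-$\AS$-set of dimension $3$, neither of which is homology equivalent to a compact real algebraic $G$-set.

In particular, neither is equivariantly homotopy equivalent to a compact real algebraic $G$-set, or equivariantly homeomorphic to a real algebraic $G$-set.
\end{cor}

\begin{proof}
Take $M(N)$ and $M'(N)$, where $N$ is the surface given by proposition \ref{propgroup}.
\end{proof}

\begin{rem}
There are nonsingular examples in every dimension $7+k$, $k \geq 0$. Add $k$ handles to the surface of example \ref{ex256} and use them to obtain a connected covering with group $G \times \Z_2^k$, in such a way that its class projects to $\cl(N)$. This class is not flat, and theorem \ref{thmain} applies with $r = 5+k$.
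\end{rem}

\section{Additive invariants} \label{secadd}

Following \cite{Pri}, an \emph{additive invariant} of $G$-$\AS$-sets is a map $e$, with values in an abelian group, which is invariant under equivariant homeomorphisms with $\AS$-graph and satisfies $e(X) = e(Y) + e(X \setminus Y)$ for every equivariant inclusion $Y \subset X$. Such a map is determined by its values on compact nonsingular $G$-$\AS$-sets (see \cite{Pri}, section 5.3). Although some of these have no algebraic homotopy type, the algebraic ones are enough.

\begin{theo} \label{thadditive}
Let $G$ be any finite group. An additive invariant of $G$-$\AS$-sets which vanishes on all compact nonsingular real algebraic $G$-sets is zero.
\end{theo}

\begin{proof}
We show that $e(X) = 0$ by induction on $n := \dim X$, for all $G$ and $e$ at once. Finite sets are algebraic, so let $n \geq 1$. By equivariant compactification and resolution of singularities, together with the induction hypothesis, we may suppose that $X$ is compact and nonsingular. The induction hypothesis also shows that $e(X)$ is unchanged by equivariant blowings-up with nowhere dense centres.

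Two equivariantly diffeomorphic compact nonsingular $G$-$\AS$-sets are equivariantly Nash diffeomorphic: approximate the diffeomorphism by a polynomial map, average, and project onto the target along its normal bundle. A Nash diffeomorphism between compact sets has $\AS$-graph. By theorem \ref{thdmp}, $e$ therefore vanishes on boundaries, and it defines a homomorphism on the unoriented equivariant bordism group $\mathfrak{N}^G_n$.

The set $X$ is a disjoint union of sets $G \times_K X_0$, with $X_0$ connected. Composing $e$ with induction from $K$, and dividing $K$ by the kernel of its action, we are reduced to an effective action on a connected $X$. If $G$ is trivial, we conclude by theorem \ref{thtognoli} with $B$ a point, that is by the Nash--Tognoli theorem.

Suppose that $G$ is a nontrivial $2$-group and let $z$ be a central involution. After blowing up the fixed point set of $z$, this set is a hypersurface or is empty. Divide $X \times [-1,1]$ by the involution $(x,t) \mapsto (zx,-t)$, whose fixed point set has codimension $2$. The quotient of a Euclidean plane bundle by $\pm 1$ is naturally a plane bundle, so we obtain a compact smooth $G$-manifold with boundary $X$. Hence $e(X) = 0$.

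For an arbitrary $G$, equivariant resolution (\cite{BM}) allows us to assume that the action is free outside a finite union of invariant smooth hypersurfaces. An element $g$ of odd order which fixes a point acts trivially on the conormal lines of the hypersurfaces through it. Its fixed point set is then transverse to each of them, so it meets their complement, and $g = 1$. Thus all stabilizers are $2$-groups.

Let $P$ be a Sylow $2$-subgroup and let $\theta$ be the multiplication by $[G/P]$ in equivariant bordism. If $Q$ is a $2$-subgroup, $1 + \theta$ acts on $\mathfrak{N}^G_*(G/Q) = \mathfrak{N}^Q_*$ through the Burnside ring of $Q$ modulo $2$. This is a finite local ring, whose maximal ideal consists of the classes of even cardinality (\cite{tD}, chapter IV). So $1 + \theta$ is nilpotent on $\mathfrak{N}^G_*(G/Q)$ and, by induction on the cells of $X$, on $\mathfrak{N}^G_*(X)$.

Applying this to the identity of $X$, we find that $X$ is bordant to a disjoint union of manifolds $(G/P)^j \times X$ with $j \geq 1$. These are disjoint unions of manifolds $G \times_Q X$ with $Q$ a $2$-group, on which $e$ vanishes by the previous cases.
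\end{proof}

\begin{thebibliography}{99}

\bibitem{AK-PL} S. Akbulut, H. King, \emph{Real algebraic structures on topological spaces}, Publ. Math. IH\'ES 53 (1981), 79--162.

\bibitem{AK-H} S. Akbulut, H. King, \emph{All compact manifolds are homeomorphic to totally algebraic real algebraic sets}, Comment. Math. Helv. 66 (1991), 139--149.

\bibitem{AK} S. Akbulut, H. King, \emph{Topology of real algebraic sets}, MSRI Publications 25, Springer, 1992.

\bibitem{BD} R. Benedetti, M. Ded\`o, \emph{Counterexamples to representing homology classes by real algebraic subvarieties up to homeomorphism}, Compositio Math. 53 (1984), 143--151.

\bibitem{BM} E. Bierstone, P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

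\bibitem{Bog} F. A. Bogomolov, \emph{The Brauer group of quotient spaces of linear representations}, Izv. Akad. Nauk SSSR Ser. Mat. 51 (1987), 485--516.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem{CF} P. E. Conner, E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{Cox} D. A. Cox, \emph{The \'etale homotopy type of varieties over $\R$}, Proc. Amer. Math. Soc. 76 (1979), 17--22.

\bibitem{COS} O. A. Cruz, G. Ortega, C. Segovia, \emph{Extending free actions of finite groups on unoriented surfaces}, arXiv:2307.05863.

\bibitem{tD} T. tom Dieck, \emph{Transformation groups}, de Gruyter, 1987.

\bibitem{Dov} K. H. Dovermann, \emph{Strongly algebraic realization of dihedral group actions}, Pacific J. Math. 305 (2020), no. 2.

\bibitem{DM} K. H. Dovermann, M. Masuda, \emph{Algebraic realization of manifolds with group actions}, Adv. Math. 113 (1995), 304--338.

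\bibitem{DMP} K. H. Dovermann, M. Masuda, T. Petrie, \emph{Fixed point free algebraic actions on varieties diffeomorphic to $\R^n$}, in Topological methods in algebraic transformation groups, Progr. Math. 80, Birkh\"auser, 1989, 49--80.

\bibitem{GF} G. Fichou, \emph{Equivariant virtual Betti numbers}, Ann. Inst. Fourier 58 (2008), 1--27.

\bibitem{KP} K. Kurdyka, A. Parusi\'nski, \emph{Arc-symmetric sets and arc-analytic mappings}, Panor. Synth\`eses 24, Soc. Math. France, 2007, 33--67.

\bibitem{MCP-ACF} C. McCrory, A. Parusi\'nski, \emph{Algebraically constructible functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 30 (1997), 527--552.

\bibitem{MCP} C. McCrory, A. Parusi\'nski, \emph{The weight filtration for real algebraic varieties}, in Topology of stratified spaces, MSRI Publications 58, Cambridge Univ. Press, 2011, 121--160.

\bibitem{PS} D. H. Park, D. Y. Suh, \emph{Linear embeddings of semialgebraic $G$-spaces}, Math. Z. 242 (2002), 725--742.

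\bibitem{Pri} F. Priziac, \emph{Quotients and invariants of $\AS$-sets equipped with a finite group action}, arXiv preprint, 2019.

\bibitem{Pri-C} F. Priziac, \emph{Quotients of real algebraic sets and $\AS$-sets equipped with a linearizable compact group action}, arXiv:2607.05982.

\bibitem{Sam} E. Samperton, \emph{Free actions on surfaces that do not extend to arbitrary actions on $3$-manifolds}, arXiv:2107.06982.

\bibitem{Suh} D. Y. Suh, \emph{Quotients of real algebraic $G$ varieties and algebraic realization problems}, Osaka J. Math. 33 (1996), 399--410.

\bibitem{Was} A. G. Wasserman, \emph{Simplifying group actions}, Topology Appl. 75 (1997), 13--31.

\end{thebibliography}

\end{document}
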